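\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,paralist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\RG}{\mathbf{R}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\Defn}[1]{\textbf{#1}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\coker}{coker}

\title{Toric chordality for arbitrary polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the primitive intersection Betti numbers $g_k$ of an arbitrary convex polytope control the geometry of the cycles in its boundary. Beyond $k=2$, where rigidity of frameworks is available, such results were confined to simplicial polytopes.
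\begin{compactitem}[$\circ$]
\item We prove a quantitative lower bound theorem for all $d$-polytopes and all $k\le\frac d2$: each independent $(k-1)$-cycle of a subcomplex that survives the addition of two layers of faces contributes $\binom{d+1}{k}$ to $g_k$.
\item As a consequence, polytopes with $g_2=0$ are coarsely trees, with constants independent of the dimension.
\item We prove Kalai's conjecture that $g_k$ diverges under approximation of a smooth convex body without assuming that the polytopes are simplicial, and with the optimal rate for $C^2$-bodies.
\item Finally, by perturbing a nonsimplicial polytope, we disprove McMullen's conjecture that the triangulation in the generalized lower bound theorem is regular.
\end{compactitem}
\end{abstract}

\maketitle

\section*{Introduction}

The hard Lefschetz theorem says that the numbers $g_k$ of a convex polytope are nonnegative. It does not say what they measure. Kalai \cite{Kalai87} gave a first answer by finding a stress near every chordless cycle of a simplicial polytope. Murai and Nevo \cite{MN} then characterized the simplicial polytopes with $g_k=0$ through a canonical triangulation, and Adiprasito's toric chordality \cite{A} connected $g_k$ to the homology of induced subcomplexes. This line of thought led Adiprasito, Nevo and Samper \cite{ANS} to a proof of Kalai's conjecture \cite{Kalai94} that $g_k$ tends to infinity along simplicial approximations of a smooth convex body; see Hakavuori \cite{Hak} for the nonlinear part of that conjecture.

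The numbers $g_k$, however, are defined for \emph{all} polytopes \cite{Stanley}, and they are nonnegative by Karu's theorem \cite{Karu}. For $k=2$ they still count stresses of a framework \cite{Whiteley,Kalai87}. For larger $k$ there is no face ring to work with, and we are not aware of any earlier link between $g_k$ and cycles. This leaves two problems:
\begin{compactenum}[\rm (A)]
\item find the form of chordality that $g_k$ controls in an arbitrary polytope, and
\item decide whether nonsimplicial faces allow one to approximate a smooth body while $g_k$ stays bounded.
\end{compactenum}
We solve both. The simplicial statements are false as they stand (Example~\ref{ex:hyper}), but they can be repaired by letting a cycle bound in a slightly larger complex. If $N\Gamma$ is the union of the proper faces that meet a subcomplex $\Gamma\subset\partial P$, we prove in Theorem~\ref{thm:main} that
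\[
g_k(P)\ \ge\ \binom{d+1}{k}\cdot\rk\big[\wt H_{k-1}(\Gamma)\longrightarrow \wt H_{k-1}(N^2\Gamma)\big],\qquad 1\le k\le \tfrac d2 .
\]
The main step is a local form of the hard Lefschetz theorem. Stars of vertices are no longer rigid, and we recover rigidity from the quotients of $P$ by its faces, each taken with a suitable shift in degree. The answer to (B) is then negative (Theorem~\ref{thm:smooth}).

Nonsimplicial polytopes also have something to say about the simplicial theory. McMullen \cite{McM} conjectured that the triangulation in the generalized lower bound theorem is always regular; see also \cite{MN}. We give a counterexample in dimension $7$ (Theorem~\ref{thm:nonregular}).

Two things are not achieved here. We do not prove Stanley's conjecture that the $g$-vector of every polytope is an $M$-sequence, and we give only a necessary condition for $g_k=0$, not a classification.

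\section{Reminder: The simplicial case}\label{sec:reminder}

Homology has real coefficients, and $P$ is a convex $d$-polytope. We write $g_k(P)$ for the entries of its toric $g$-vector \cite{Stanley}. For instance,
\[
g_2(P)\ =\ f_1(P)+\sum_{\dim F=2}\big(f_0(F)-3\big)-d\,f_0(P)+\tbinom{d+1}{2}.
\]
A triangulation of $P$ is \Defn{$k$-stacked} if it has no interior faces of dimension $\le d-k$. For simplicial $P$ and $k\le\frac d2$, the two results we start from are the following.
\begin{compactenum}[\rm (A)]
\item Every induced subcomplex $\Gamma$ of $\partial P$ satisfies $\dim\wt H_{k-1}(\Gamma)\le g_k(P)$ \cite{A}.
\item We have $g_k(P)=0$ if and only if $P$ has a $k$-stacked triangulation without new vertices, and this triangulation is unique \cite{MN,McM}.
\end{compactenum}
Neither holds in general.

\begin{exm}\label{ex:hyper}
The hypersimplex $\operatorname{conv}\{e_i+e_j:1\le i<j\le5\}$ is a $4$-polytope with $10$ vertices, $30$ edges and triangular $2$-faces, so $g_2=0$. The vertices $12,23,34,45,51$ induce a pentagon, so (A) fails. A $2$-stacked triangulation on $10$ vertices has exactly $30$ edges, but the octahedral facets cannot be triangulated without new edges. So (B) fails as well.
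\end{exm}

For a subcomplex $\Gamma$ of $\partial P$, the \Defn{neighborhood} $N\Gamma$ is the subcomplex generated by the proper faces that meet $\Gamma$. We write $N^2\Gamma=N(N\Gamma)$, and so on.

\section{Sheaves on face lattices and two theorems of combinatorial intersection cohomology}\label{sec:sheaves}

We use the theory of \cite{BBFK,BL}; see \cite{Braden} for a survey. Place $P$ in an affine hyperplane of $V=\R^{d+1}$ missing the origin. For a face $F$, possibly $\varnothing$ or $P$, let $V_F$ be its linear span, let $\rho(F)=\dim V_F=\dim F+1$, and let $A_F$ be the ring of polynomials on $V_F$. Linear forms have degree $1$.

A \Defn{sheaf} $\cM$ assigns to each face $F$ a finitely generated graded $A_F$-module $\cM_F$, its \Defn{stalk}, together with compatible $A_G$-linear restriction maps $\cM_G\to\cM_F$ for $F\subset G$. All maps preserve degrees, and $\cM(-i)$ is $\cM$ with degrees raised by $i$. For a subcomplex $\Gamma$, the module $\cM(\Gamma)$ consists of the compatible families $(m_F)_{F\in\Gamma}$. The cohomology of $\cM$ on $\Gamma$ is computed by the complex
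\[
\RG(\Gamma;\cM),\qquad \RG^p(\Gamma;\cM)\ =\ \bigoplus_{F_0\subsetneq\dots\subsetneq F_p\ \text{in}\ \Gamma}\cM_{F_0}.
\]
A sheaf is \Defn{flabby} if all maps $\cM_F\to\cM(\partial F)$ are onto. In that case every section over a subcomplex extends, and $\cM(\Gamma)\to\RG(\Gamma;\cM)$ is a quasi-isomorphism. A flabby sheaf with free stalks is \Defn{pure}.

For a complex $B$ of graded $A_G$-modules, $\Tor_j(B)$ denotes the cohomology in position $-j$ of the Koszul complex $B\otimes\bigwedge V_G^*$, and $\Tor_j(B)_k$ its part of degree $k$. For a module $M$ we abbreviate $\ol M=\Tor_0(M)=M/V_G^*M$. If $B$ is concentrated in degree $0$, then
\begin{equation}\label{eq:trivial}
\Tor_1(B)_k\ =\ \textstyle\bigwedge^kV_G^*\otimes H^{k-1}(B).
\end{equation}

For each face $F$, the \Defn{minimal extension sheaf} $\cL^F$ is the pure sheaf such that $\cL^F_G=0$ unless $G\supset F$, such that $\cL^F_F=A_F$, and such that $\ol{\cL^F_G}\to\ol{\cL^F(\partial G)}$ is an isomorphism for $G\supsetneq F$. Put $\cL=\cL^\varnothing$. Its part of degree $0$ is the constant sheaf $\R$. We rely on two results.
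\begin{compactenum}[\rm (A)]
\item \emph{The decomposition theorem \cite{BBFK,BL}.} Every pure sheaf is a direct sum of sheaves $\cL^F(-i)$.
\item \emph{The hard Lefschetz theorem \cite{Karu}, together with \cite{BBFK,BL}.} Let $Q$ be an $e$-polytope, let $\Theta$ be a basis of the linear forms vanishing at an interior point of $Q$, and let $\ell$ be a linear form that is positive there. Then $\Theta$ is a regular sequence on $\cL(\partial Q)$. On $IH=\cL(\partial Q)/\Theta\cL(\partial Q)$, the map $\ell:IH^{i-1}\to IH^i$ is injective for $2i\le e+1$, and its cokernel has dimension $g_i(Q)$ for $2i\le e$.
\end{compactenum}

\begin{lem}\label{lem:tor}
Let $F\subsetneq G$ be faces. Over $A_G$, we have $\Tor_j(\cL^F(\partial G))=0$ for $j\ge2$, and
\[
\Tor_1(\cL^F(\partial G))_i\ =\ 0\qquad\text{for }\ 2i\le\rho(G)-\rho(F).
\]
\end{lem}

\begin{proof}
The quotient polytope $Q=G/F$ lies in $V_G/V_F$ and has dimension $\rho(G)-\rho(F)-1$. Extend scalars in the sheaf $\cL$ of $Q$ from the polynomials on $V_G/V_F$ to $A_G$. This extension is flat, and the result has the properties defining $\cL^F$ on the faces of $G$. So the groups in question are those of $\cL(\partial Q)$. By (B), these are the kernel and the cokernel of $\ell$ on $IH$.
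\end{proof}

Let $\cL^+$ be obtained from $\cL$ by replacing the stalk $\R$ at the empty face with $0$. The kernel of $\RG(\Gamma;\cL)\to\RG(\Gamma;\cL^+)$ is the augmented cochain complex of the barycentric subdivision of $\Gamma$, shifted by one position and placed in degree $0$. Since $\cL$ is flabby,
\begin{equation}\label{eq:cone}
\text{the cone of }\ \cL(\Gamma)\longrightarrow\RG(\Gamma;\cL^+)\ \text{ has cohomology }\wt H^*(\Gamma),\text{ in degree }0.
\end{equation}
Together with \eqref{eq:trivial}, the same observation gives an exact sequence over $A_P$,
\begin{equation}\label{eq:les}
\Tor_1\big(\RG(\Gamma;\cL^+)\big)_k\ \xrightarrow{\ \pi\ }\ \textstyle\bigwedge^kV^*\otimes\wt H^{k-1}(\Gamma)\ \longrightarrow\ \ol{\cL(\Gamma)}_k ,
\end{equation}
in which $\pi$ is induced by projecting $\cL^+$ to its part of degree $0$.

\section{The quantitative lower bound theorem (for all polytopes)}\label{sec:main}

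\begin{thm}\label{thm:main}
Let $P$ be any $d$-polytope, let $1\le k\le\frac d2$, and let $\Gamma$ be a subcomplex of $\partial P$. Then
\[
\binom{d+1}{k}\cdot\rk\big[\wt H_{k-1}(\Gamma)\longrightarrow\wt H_{k-1}(N^2\Gamma)\big]\ \le\ g_k(P).
\]
\end{thm}

The plan of the proof comes from the simplicial theory. The classes in \eqref{eq:les} are analogues of the socle classes of Novik and Swartz \cite{NS}, and they are detected by a complex of stars, as in \cite{Swartz,ANS,AY}. What fails for a general polytope is the Lefschetz property of a star: a vertex of a nonsimplicial facet can flex out of the hyperplane of that facet. The next lemma is the substitute.

From now on, sheaves live on the faces of $\partial P$. For a nonempty face $F$, let $\cT^F$ be the quotient of $\cL$ with stalk $\cL_G$ at the faces $G\supset F$, and stalk $0$ elsewhere. The faces containing $F$ are closed under intersection. Hence, for $G\supsetneq F$, the module $\cT^F(\partial G)$ is the module of sections of $\cL$ over the closed star of $F$ in $\partial G$. It follows that $\cT^F$ is pure; compare \cite{BM,Braden}.

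\begin{lem}[Local rigidity]\label{lem:rigid}
Let $v$ be a vertex, let $\Gamma'\supset N^2v$ be a subcomplex of $\partial P$, and let $k\le\frac d2$. Then the map
\[
\Tor_1\big(\RG(\Gamma';\cL^+)\big)_k\ \longrightarrow\ \Tor_1\big(\RG(\Gamma';\cT^v)\big)_k
\]
is zero.
\end{lem}

For the proof we need a resolution with good degree bounds. It is a form of a complex known from toric Koszul duality \cite{BrL,Braden}, and we give a direct construction.

\begin{lem}\label{lem:res}
There is an exact sequence $0\to\cL^+\to\cC^0\to\cC^1\to\cdots$, split on every stalk, in which $\cC^p$ is a direct sum of sheaves $\cL^F(-i)$ with
\[
1\ \le\ \rho(F)\ \le\ 2i+p+1 .
\]
\end{lem}

\begin{proof}
\textbf{Construction.} Let $\cQ$ be a nonnegatively graded sheaf with free stalks and $\cQ_\varnothing=0$. We embed it in a sheaf $\cC=\bigoplus_{F\neq\varnothing} U_F\otimes\cL^F$, choosing the graded vector spaces $U_F$ and the embedding in order of increasing dimension.

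Suppose the proper faces of $G$ have been treated. The summands chosen so far have a stalk at $G$ that is a minimal free cover of $\cC(\partial G)$. Lift the map $\cQ_G\to\cC(\partial G)$ to this cover. Put
\[
U_G\ =\ \ker\big[\,\ol{\cQ_G}\longrightarrow\ol{\cC(\partial G)}\,\big],
\]
and map $\cQ_G$ to $U_G\otimes A_G$ by lifting a projection of $\ol{\cQ_G}$ onto $U_G$. Then $\ol{\cQ_G}\to\ol{\cC_G}=\ol{\cC(\partial G)}\oplus U_G$ is injective, and its image contains $U_G$. So $\cQ_G\to\cC_G$ is a split injection, its cokernel is free, and
\begin{equation}\label{eq:coker}
\ol{(\cC/\cQ)_G}\ =\ \coker\big[\,\ol{\cQ_G}\longrightarrow\ol{\cC(\partial G)}\,\big].
\end{equation}
Starting from $\cQ^0=\cL^+$, embed $\cQ^p$ in $\cC^p$ in this way and put $\cQ^{p+1}=\cC^p/\cQ^p$. Write $U^p_G$ for the multiplicity spaces of $\cC^p$.

\textbf{Degree bounds.} We show that $(U^p_G)_i\ne0$ implies $\rho(G)\le2i+p+1$. We use induction on $\rho(G)$, for all $p$ at once. The claim is trivial for vertices, so let $\rho(G)\ge2$. Consider the complex of $A_G$-modules
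\[
D:\qquad D^{-1}=\cL(\partial G)\ \longrightarrow\ D^0=\cC^0(\partial G)\ \longrightarrow\ D^1=\cC^1(\partial G)\ \longrightarrow\ \cdots .
\]
We have $\ol{\cQ^0_G}=\ol{D^{-1}}$ by the definition of $\cL$. Inductively, \eqref{eq:coker} identifies $\ol{\cQ^p_G}$ with the cokernel of $\ol{D^{p-2}}\to\ol{D^{p-1}}$, and its map to $\ol{D^p}$ is induced by the differential. Hence
\[
U^p_G\ =\ H^{p-1}\big(\,\ol{D^\bullet}\,\big).
\]
By Lemma~\ref{lem:tor}, the spectral sequence with terms $\Tor_j(D^q)$, which converges to $\Tor_{j-q}(D)$, has only the rows $j=0,1$. So if $(U^p_G)_i\ne0$, then either $\Tor_{1-p}(D)_i\ne0$ or $\Tor_1(D^{p+1})_i\ne0$.

Consider the first case. The sheaves $\cC^p$ are flabby and $\partial G$ is a sphere. By \eqref{eq:cone}, the only cohomology of $D$ is therefore $\R$, in position $\rho(G)-2$ and degree $0$. Thus $\Tor_{1-p}(D)=\bigwedge^{\rho(G)-1-p}V_G^*$, and $\rho(G)=i+p+1\le 2i+p+1$.

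In the second case, $\cC^{p+1}$ has a summand $\cL^F(-i')$ with $F\subsetneq G$ and $\Tor_1(\cL^F(\partial G))_{i-i'}\ne0$. Lemma~\ref{lem:tor} gives $2(i-i')\ge\rho(G)-\rho(F)+1$, and the induction hypothesis gives $2i'\ge\rho(F)-p-2$. Adding these inequalities proves the claim.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:rigid}}]
The map $\cL^+\to\cT^v$ extends to $\cC^0$. Indeed, suppose it has been extended over $\partial G$, and choose a free complement of $\cL^+_G$ in $\cC^0_G$. Its map to $\cT^v(\partial G)$ lifts to $\cT^v_G$, because $\cT^v$ is flabby.

A summand $\cL^F(-i)$ of $\cC^0$ can map nontrivially to $\cT^v$ only if $F$ and $v$ lie in a common proper face. In that case all proper faces containing $F$ belong to $N^2v$, so $\RG(\Gamma';\cL^F)=\RG(\partial P;\cL^F)$. The map of the lemma therefore factors through a sum of groups
\[
\Tor_1\big(\cL^F(\partial P)\big)_{k-i},\qquad\rho(F)\le2i+1 .
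\]
These vanish by Lemma~\ref{lem:tor}, since $2(k-i)\le d-2i\le\rho(P)-\rho(F)$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
Put $\Gamma'=N^2\Gamma$. Orient the faces of $\Gamma$ and form the complex of sheaves
\[
\cT^\bullet,\qquad\cT^p\ =\ \bigoplus_{F\in\Gamma,\ \dim F=p}\cT^F\qquad(p\ge0),
\]
whose differential consists of the quotient maps $\cT^F\to\cT^G$, with the signs of the cellular coboundary. It receives a map from $\cL^+$. The $\cT^F$ are flabby and supported in $\Gamma'$, so $\RG(\Gamma';\cT^\bullet)$ is quasi-isomorphic to $T^\bullet=\cT^\bullet(\partial P)$.

By the decomposition theorem and Lemma~\ref{lem:tor}, $\Tor_{p+1}(T^p)=0$ for all $p\ge1$. Hence $\Tor_1(T^\bullet)\to\Tor_1(T^0)$ is injective. With Lemma~\ref{lem:rigid} we conclude that
\begin{equation}\label{eq:zero}
\Tor_1\big(\RG(\Gamma';\cL^+)\big)_k\ \longrightarrow\ \Tor_1(T^\bullet)_k\qquad\text{is zero.}
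\end{equation}

Now project to degree $0$. There, $\RG(\Gamma';\cL^+)$ computes $H^*(\Gamma')$, and $T^\bullet$ is the cellular cochain complex of $\Gamma$. The induced map $H^*(\Gamma')\to H^*(\Gamma)$ is the restriction. To see this, restrict all sheaves to $\Gamma$. This does not change the sections of $\cT^\bullet$ in degree $0$. Moreover, the stalk of $\cT^\bullet$ in degree $0$ at a face of $\Gamma$ is the cochain complex of that face. So on $\Gamma$, in degree $0$, the map $\cL^+\to\cT^\bullet$ is the cellular resolution of the constant sheaf.

Let $r:\wt H^{k-1}(\Gamma')\to\wt H^{k-1}(\Gamma)$ be the restriction, and apply \eqref{eq:les} to $\Gamma'$. By \eqref{eq:trivial} and \eqref{eq:zero}, the image of $\pi$ lies in $\bigwedge^kV^*\otimes\ker r$. Therefore
\[
\binom{d+1}{k}\cdot\rk r\ \le\ \dim\coker\pi\ \le\ \dim\ol{\cL(\Gamma')}_k\ \le\ \dim\ol{\cL(\partial P)}_k\ =\ g_k(P),
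\]
where the third inequality holds because $\cL$ is flabby.
\end{proof}

Cycles above the middle dimension are handled by duality.

\begin{cor}\label{cor:dual}
In the situation of Theorem~\ref{thm:main},
\[
\binom{d+1}{k}\cdot\rk\big[\wt H_{d-k-1}(\Gamma)\longrightarrow\wt H_{d-k-1}(N^3\Gamma)\big]\ \le\ g_k(P).
\]
\end{cor}

\begin{proof}
Let $\Omega$ be generated by the proper faces that do not belong to $N^3\Gamma$. It is disjoint from $N^2\Gamma$, so
\[
\partial P\setminus N^3\Gamma\ \subset\ \Omega\ \subset\ N^2\Omega\ \subset\ \partial P\setminus\Gamma .
\]
By Alexander duality, the rank in question is the rank of this composite inclusion on $\wt H_{k-1}$. Apply Theorem~\ref{thm:main} to $\Omega$.
\end{proof}

\section{Interlude: Elementary polytopes are coarsely trees}

Kalai calls a polytope \Defn{elementary} if $g_2=0$. For $d\ge4$, the simplicial ones are trees of simplices \cite{Kalai87}. Example~\ref{ex:hyper} shows that this description breaks down in general, but it survives on a large scale. Let $G(P)$ be the graph on the vertices of $P$ in which two vertices are adjacent if they lie in a common facet.

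\begin{thm}\label{thm:tree}
Let $d\ge4$ and $g_2(P)<\binom{d+1}{2}$. If a vertex $m$ lies on a shortest path from $x$ to $y$ in $G(P)$, then every path from $x$ to $y$ in $G(P)$ comes within distance $11$ of $m$.
\end{thm}

This is Manning's bottleneck criterion \cite{Manning}. It implies that $G(P)$ is quasi-isometric to a tree, with constants independent of $P$ and $d$.

\begin{proof}
Suppose that a second path from $x$ to $y$ stays at distance at least $12$ from $m$. Replace each step of the two paths by an edge path of $P$ inside a facet. This gives a $1$-cycle $z$, carried by the union $\Gamma$ of these edge paths. Every vertex of $N^2\Gamma$ is within distance $3$ of one of the two original paths.

Define the \emph{level} of a vertex as its distance from $x$, and let $t$ be the level of $m$. A vertex of level $t$ or $t+1$ that is within distance $3$ of the shortest path is within distance $7$ of $m$; call such a vertex \emph{near}. All other vertices of $N^2\Gamma$ of these two levels have distance at least $9$ from $m$.

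Let $c$ be the $1$-cochain on $N^2\Gamma$ that records the change of level on edges between near vertices and vanishes on all other edges. If $c$ is nonzero on an edge of a face, then all vertices of that face are near, and $c$ is a coboundary on the face. So $c$ is a cocycle. It takes the value $1$ on the edge path following the shortest path and the value $0$ on the other one. Hence $z$ does not bound in $N^2\Gamma$, contradicting Theorem~\ref{thm:main}.
\end{proof}

\section{Approximation of smooth bodies}

We equip $S^{d-1}$ with its angular metric.

\begin{lem}\label{lem:mesh}
Let $\varepsilon\le\frac1{14}$. Suppose that some homeomorphism $\partial P\to S^{d-1}$ maps every face to a set of diameter at most $\varepsilon$. Then, for $1\le k\le\frac d2$,
\[
g_k(P)\ \ge\ \binom{d+1}{k}\,(14\varepsilon)^{1-d}.
\]
\end{lem}

\begin{thm}\label{thm:smooth}
Let $K\subset\R^d$ be a convex body, and let $1\le k\le\frac d2$.
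\begin{compactenum}[\rm (A)]
\item If $K$ has $C^1$ boundary or is strictly convex, then $g_k(P_n)\to\infty$ for every sequence of polytopes $P_n$ converging to $K$ in the Hausdorff metric.
\item Suppose that $K=K_0+rB$, where $K_0$ is compact and convex, $r>0$ and $B$ is the unit ball. Then every polytope $P$ within Hausdorff distance $\delta\le r/112^2$ of $K$ satisfies
\[
g_k(P)\ \ge\ \binom{d+1}{k}\left(\frac{r}{112^2\,\delta}\right)^{\frac{d-1}{2}}.
\]
\end{compactenum}
\end{thm}

\begin{rem}
By Blaschke's rolling theorem, (B) applies to every body with $C^2$ boundary. The exponent is optimal already for the ball: the convex hull of a generic $\sqrt\delta$-separated net in the sphere is within distance $O(\delta)$ of it and has $O(\delta^{-(d-1)/2})$ faces. For simplicial polytopes and smooth bodies, divergence and the order of growth are due to \cite{ANS}, where the strategy of packing many small cycles also originates.
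\end{rem}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:mesh}}]
Identify $\partial P$ with $S^{d-1}$. Choose a maximal set of points $p_1,\dots,p_m$ at mutual distances greater than $14\varepsilon$. The caps of radius $14\varepsilon$ around them cover the sphere. Each has normalized volume at most $(14\varepsilon)^{d-1}$, so $m\ge(14\varepsilon)^{1-d}$.

For each $j$, choose a $k$-dimensional subspace $E_j\subset p_j^\perp$, and put
\[
Z_j\ =\ \{\cos(4\varepsilon)\,p_j+\sin(4\varepsilon)\,u:\ u\in E_j,\ |u|=1\}.
\]
This $(k-1)$-sphere has distance $4\varepsilon$ from $S^{d-1}\cap E_j^\perp$, and it generates $\wt H_{k-1}(S^{d-1}\setminus E_j^\perp)$. Let $\Gamma_j$ be generated by the faces meeting $Z_j$. Then $N^2\Gamma_j$ lies within distance $3\varepsilon$ of $Z_j$. So it avoids $E_j^\perp$, and $Z_j$ does not bound in it. It also lies within distance $7\varepsilon$ of $p_j$, so the complexes $N^2\Gamma_j$ are pairwise disjoint. Apply Theorem~\ref{thm:main} to $\Gamma=\bigcup_j\Gamma_j$.
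\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:smooth}}]
Let $\eta(P)$ be the largest angle between two outer normals at one vertex of $P$. For each nonempty proper face $F$, choose a unit vector $u_F$ in the relative interior of its normal cone. Send the barycenter of $F$ to $u_F$, extend linearly over the barycentric subdivision, and normalize. This is a homeomorphism $\partial P\to S^{d-1}$. It maps $F$ into the union of the normal cones of its vertices, each of which contains $u_F$. So Lemma~\ref{lem:mesh} applies whenever $2\eta(P)\le\varepsilon\le\frac1{14}$.

If $K$ has $C^1$ boundary, then $\eta(P_n)\to0$. Otherwise a subsequence would produce a boundary point of $K$ with two different outer normals. If $K$ is strictly convex, then the diameters of the proper faces of $P_n$ tend to $0$, and we use radial projection from an interior point of $K$ instead. This proves (A).

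For (B), write a vertex of $P$ as $y+z$ with $y\in K_0$ and $|z|\le r+\delta$. Let $u$ be an outer unit normal at this vertex. Comparing support functions gives $\langle z,u\rangle\ge r-\delta$. So the angle $\theta$ between $z$ and $u$ satisfies $\cos\theta\ge\frac{r-\delta}{r+\delta}$, that is, $\tan^2\frac\theta2\le\frac\delta r$. Hence $\eta(P)\le4\sqrt{\delta/r}$, and we may take $\varepsilon=8\sqrt{\delta/r}$.
\end{proof}

\section{The case of equality: a counterexample to McMullen's conjecture}

A triangulation is \Defn{regular} if it is induced by the lower faces of a lifting of its vertices. McMullen's conjecture asserts this for the $k$-stacked triangulation of a simplicial $d$-polytope with $g_k=0$ and $k\le\frac d2$.

\begin{thm}\label{thm:nonregular}
There is a simplicial $7$-polytope with $12$ vertices and $g_3=0$ whose $3$-stacked triangulation is not regular.
\end{thm}

We start from a Lawrence polytope, whose triangulations correspond to zonotopal tilings, and from the classical nonregular tiling associated with the complete quadrangle; see \cite{DRS} for this background. The new point is that the polytope can be made simplicial without making the triangulation regular.

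Two adjacent maximal simplices of a triangulation determine a linear dependence $w$ of their vertices, which we take to be positive on the two vertices they do not share. We call $w$ a \Defn{wall}, and view it as a functional on the space $H$ of height functions modulo linear functions. Heights inducing the triangulation are positive on all walls.

\begin{proof}
\textbf{The triangulation.} Choose four points $p_1,\dots,p_4\in\R^2$ such that the six lines $L_i=\{x:\langle u_i,x\rangle=h_i\}$ through pairs of them are pairwise nonparallel. Let $\Lambda$ be the $7$-polytope with vertices
\[
a_i=(e_i,0),\qquad b_i=(e_i,u_i)\qquad\text{in }\ \R^6\times\R^2 .
\]
Here $\dim H=4$. A set of vertices is linearly independent if it contains at most two pairs $\{a_i,b_i\}$. A face whose supporting functional involves the factor $\R^2$ contains at most one pair. So the only nonsimplicial facets of $\Lambda$ are the six facets $F_i$ on which the $i$-th coordinate $\xi_i$ vanishes.

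Let $h$ give height $0$ to $a_i$ and height $h_i$ to $b_i$. The maximal cells of the induced subdivision correspond to the intersection points $p$ of the lines. The cell of $p$ contains $a_i$ if $\langle u_i,p\rangle\le h_i$, and $b_i$ if $\langle u_i,p\rangle\ge h_i$. The double points give simplices. The triple point $p_j$ gives a cell with nine vertices and a unique dependence $w_j$, supported on the three pairs with $p_j\in L_i$. Any two of these cells meet in a simplex.

The four functionals $w_j$ vanish on $h\ne0$, so they are linearly dependent. Each line contains exactly two of the points, and any two points lie on a line. Hence all four coefficients of a nontrivial relation are nonzero. After rescaling,
\[
w_1+w_2+w_3+w_4\ =\ 0,
\]
and any three of the $w_j$ are independent. Triangulate the cell of $p_j$ as prescribed by heights with $w_j>0$. This gives a triangulation $T$ of $\Lambda$ with walls $w_1,\dots,w_4$. It has three further properties.
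\begin{compactitem}[$\circ$]
\item It is $3$-stacked, since any five vertices lie in some $F_i$.
\item Its restriction to each $F_i$ is regular. Only two of the $w_j$ are supported on $F_i$, and a small perturbation of $h$ makes both positive.
\item It has a wall $w_5$ with $w_5(h)>0$, namely any wall between two different cells. So $w_1,w_2,w_3,w_5$ is a basis of $H^*$.
\end{compactitem}

\textbf{A stable obstruction.} Rotate the line through $p_3$ and $p_4$ slightly about $p_3$, and keep the notation for the perturbed objects. The oriented matroid of $\Lambda$ does not change, so $T$ is still a triangulation, and the three properties persist. Now $w_1(h)=w_2(h)=w_3(h)=0$, while the sign of $w_4(h)\ne0$ depends on the sense of rotation. Choose it to be negative. Expressing $w_4$ in our basis and evaluating at $h$, we obtain
\begin{equation}\label{eq:obstruction}
\alpha_1w_1+\alpha_2w_2+\alpha_3w_3+w_4+\alpha_5w_5\ =\ 0\qquad\text{with all }\alpha_j>0 .
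\end{equation}
The walls, and hence the coefficients $\alpha_j$, depend continuously on the vertices. So \eqref{eq:obstruction} survives every sufficiently small perturbation of the twelve vertices in $\R^8$, and it rules out regularity.

\textbf{Making the polytope simplicial.} Let $\eta_i$ be heights on $F_i$ inducing the restriction of $T$. Move each vertex $v$ to
\[
v+\varepsilon\sum_{i:\ v\in F_i}\eta_i(v)\,e_i,\qquad\varepsilon>0\ \text{ small}.
\]
We claim that every maximal simplex $\sigma$ of $\partial T$ now spans a facet of the cone generated by the moved vertices, and that this facet contains no other vertex. This is clear if $\sigma$ is a facet of $\Lambda$. If $\sigma\subset F_i$, choose a linear function $\lambda$ such that $\eta_i-\lambda$ vanishes on $\sigma$ and is positive on the other vertices of $F_i$. On the moved vertices, $\xi_i-\varepsilon\lambda$ is $O(\varepsilon^2)$ on $\sigma$, at least a positive constant times $\varepsilon$ on the rest of $F_i$, and close to $1$ on $a_i$ and $b_i$. A correction of size $O(\varepsilon^2)$ gives the required supporting functional.

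Thus $\partial T$ is a $6$-sphere contained in the boundary complex of a cross-section $P$ of the cone, and so it is all of $\partial P$. In particular, $P$ is simplicial. The simplices of $T$ keep their orientations, so by a degree argument $T$ triangulates $P$. It is $3$-stacked, whence $g_3(P)=0$. It is not regular by \eqref{eq:obstruction}, since rescaling the vertices to lie in the cross-section does not affect regularity.
\end{proof}

\begin{rem}
We do not settle the weaker conjecture that these triangulations are always shellable; see \cite{MN}.
\end{rem}

\end{document}
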